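\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand\AA{\mathbb{A}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\Ad{\mathbf{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\supp{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{terminology}{Terminology}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic polynomials and norms]
{Values of quadratic polynomials represented by norms: a short proof}
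\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $P(t)$ be a polynomial of degree two over a number field $k$, and let
  $K/k$ be a finite extension. For $k=\QQ$, Derenthal, Smeets and Wei proved
  that the Brauer--Manin obstruction controls the Hasse principle and weak
  approximation for the equation $P(t)=N_{K/k}(z)$. Their proof rests on a
  long analytic argument of Browning and Heath-Brown and, for split $P(t)$, on
  the circle method. We replace both by one short elementary argument, which
  works over every number field.
\end{abstract}

\subjclass[2020]{14G05 (11D57, 14G12, 11N36)}

\maketitle

\tableofcontents

\section{Introduction}

Fix a number field $k$, a field extension $K/k$ of degree $n$ and a non-zero
polynomial $P(t) \in k[t]$. For which $t \in k$ is $P(t)$ a norm from $K$? In
geometric terms, one asks for the rational points of the hypersurface
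$X \subset \AA^{n+1}_k$ with equation
\begin{equation}\label{eq:X}
  P(t)=N_{K/k}(z).
\end{equation}

According to a conjecture of Colliot-Th\'el\`ene \cite{CT03}, the rational
points of a smooth proper model $X^c$ of $X$ should be dense in its
Brauer--Manin set. For constant $P(t)$, this is due to Sansuc \cite{San81}.
For quadratic $P(t)$ with two distinct roots in $k$, it was proved with the
circle method, by Heath-Brown and Skorobogatov \cite{HBSko02} over $\QQ$ and
by Swarbrick Jones \cite{SJ13} in general. Derenthal, Smeets and Wei
\cite[Theorem~2]{DSW15} completed the quadratic case over $\QQ$. They reduced
the case of irreducible $P(t)$ to \cite[Theorem~2]{BHB12}, whose proof takes
up most of a paper of 67 pages by Browning and Heath-Brown. Browning and
Schindler \cite{BS19} gave a second proof by the fibration method, which
requires a refinement of the same analytic work. Over other number fields,
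the fibration theorems of Harpaz, Wei and Wittenberg \cite{HWW22} apply under
restrictions on the fields that split the degenerate fibers.

\medskip

The purpose of this paper is to give a short proof of
\cite[Theorem~2]{DSW15} that uses none of these analytic results. It treats
split and irreducible polynomials together, and the assumption $k=\QQ$ plays
no role in it.

\begin{theorem}\label{thm:main}
  Let $K/k$ be any extension of number fields, and let $P(t) \in k[t]$ have
  degree $2$. On every smooth proper model of the variety~\eqref{eq:X}, the
  Brauer--Manin obstruction is the only obstruction to the Hasse principle and
  to weak approximation.
\end{theorem}

For $k \ne \QQ$ and irreducible $P(t)$, this seems to be new in general. A
standard descent (Section~\ref{sec:torsors}) reduces Theorem~\ref{thm:main} to
the following statement, which is where the difficulty lies.

\begin{theorem}\label{thm:Y}
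  Let $K/k$ be an extension of number fields, let $L$ be an \'etale
  $k$-algebra of degree $2$, and let $A=L\otimes_k K$. Let $\ell: L \to k$ be
  a $k$-linear form such that the pairing $(a,b)\mapsto \ell(ab)$ is
  non-degenerate. Then the subvariety of $\Res_{A/k}\Gm$ given by
  \begin{equation}\label{eq:Y}
    \ell(N_{A/L}(x))=1
  \end{equation}
  satisfies the Hasse principle and weak approximation.
\end{theorem}

The idea is as follows. We look for a solution $x=\alpha_i y/w$, where
$y \in A$ and $w \in K$ are large algebraic integers and
$\alpha_1,\dots,\alpha_R$ is a short arithmetic progression in $L$. So we need
one of the linear forms $\ell_i(b)=\ell(\alpha_i^nb)$ to take a norm from $K$
as its value at some $b=N_{A/L}(y)$. Since $L$ has dimension $2$, any two of
these forms are coordinates on $L$. Hence the $R$ events ``$\ell_i(b)$ is a
norm'' are pairwise independent, up to congruences to small moduli. The
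Cauchy--Schwarz inequality then saves a power of $R$, while the sparseness of
norms costs only logarithms.

Several ingredients have been used before. The torsors are those of
\cite{DSW15}, modeled on \cite{HBSko02}. To factor one variable, subtract an
approximation from a counting function and estimate the remaining bilinear
form is the strategy of \cite{BHB12}, which follows Fouvry and Iwaniec
\cite{FI97} and Linnik's dispersion method. The use of a few small multipliers
goes back to Daboussi and K\'atai \cite{Kat86}; Frantzikinakis and Host
\cite{FH17} applied it to linear forms on quadratic rings. Our approximation
is a Cram\'er model, as in the related work of Green and Sawhney \cite{GS24}.

The simplification comes from two choices. First, we approximate the function
counting norms from $K$ to $k$, and not one of the two factors in $L$ as in
\cite{BHB12}. Then nothing has to be known about the distribution of the
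multipliers, and explicit $n$-th powers will do. Second, we require $w$ to be
a unit at all primes dividing the small moduli. Its norm is then
equidistributed simply because the norm is a group homomorphism, and no
exponential sum or singular series appears. What remains of the analysis is
contained in two classical estimates, proved in Section~\ref{sec:lemmas}.
Theorems~\ref{thm:Y} and~\ref{thm:main} are proved in Sections~\ref{sec:Y}
and~\ref{sec:end}.

\begin{terminology}
  A $k$-variety $V$ satisfies weak approximation if $V(k)$ is dense in
  $\prod_v V(k_v)$, where $v$ runs over the places of $k$. With this
  convention, weak approximation includes the Hasse principle. We write
  $V(\Ad_k)$ for the adelic points, and $V(\Ad_k)^{\Br}$ for those orthogonal
  to $\Br(V)$ under the Brauer--Manin pairing. Theorem~\ref{thm:main} says that
  $X^c(k)$ is dense in $X^c(\Ad_k)^{\Br}$. The symbol $\Res$ denotes Weil
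  restriction.
\end{terminology}

\section{Torsors}\label{sec:torsors}

Let $U \subset X$ be the open subset where $P(t)\ne 0$. It is smooth and
geometrically rational, so $\Br(X^c)$ is finite modulo constants and
$X^c(\Ad_k)^{\Br}$ is open. By the birational invariance of $\Br(X^c)$ and the
implicit function theorem, it is therefore enough to prove
Theorem~\ref{thm:main} for one smooth compactification $X^c$ of $U$. We use
three general facts.
\begin{itemize}
\item[(a)] If $E^c$ is a smooth compactification of a principal homogeneous
  space $E$ of a $k$-torus, then $E(k)$ is dense in $E^c(\Ad_k)^{\Br}$
  \cite[\S 8]{San81}.
\item[(b)] Given finitely many classes in $\Br(U)$, every point of
  $X^c(\Ad_k)^{\Br}$ is a limit of points of $U(\Ad_k)$ orthogonal to these
  classes. This is Harari's formal lemma \cite[Corollaire~2.6.1]{Har94}.
\item[(c)] For a $k$-torus $T'$ with character group $\widehat{T'}$, the group
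  $H^1(k,\widehat{T'})$ is finite, and the cup product gives an exact sequence
  \cite[Theorem~I.4.20]{Mil06}
  \begin{equation*}
    H^1(k,T') \to \bigoplus_v H^1(k_v,T') \to
    \Hom(H^1(k,\widehat{T'}),\QQ/\ZZ).
  \end{equation*}
\end{itemize}
The way in which (b) and (c) are combined below is standard; see
\cite[Chapter~13]{CTSko21}.

\begin{prop}\label{prop:descent}
  Let $P(t)$ be separable of degree $2$. Let $\eta$ be the class of $t$ in
  $L=k[t]/(P(t))$, and let $A=L\otimes_kK$. Suppose that, for every
  $\rho \in L^\times$, the variety
  $Y_\rho \subset \AA^1_k \times \Res_{A/k}\Gm$ given by
  \begin{equation*}
    t-\eta=\rho N_{A/L}(x)
  \end{equation*}
  satisfies weak approximation. Then $X^c(k)$ is dense in $X^c(\Ad_k)^{\Br}$.
\end{prop}

\begin{proof}
  Write $P(t)=cN_{L/k}(t-\eta)$. Inside $\Res_{L/k}\Gm \times \Res_{K/k}\Gm$,
  consider the torus $T$ and its principal homogeneous space $E$ given by
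  \begin{equation*}
    T:\ N_{L/k}(\rho)=N_{K/k}(\xi), \qquad E:\ cN_{L/k}(\rho)=N_{K/k}(\xi).
  \end{equation*}
  Choose $X^c$ so that the morphism $U \to E$, $(t,z)\mapsto(t-\eta,z)$
  extends to $X^c \to E^c$. We may assume $X^c(\Ad_k)^{\Br}\ne\emptyset$. Then
  $E^c(\Ad_k)^{\Br}\ne\emptyset$, and (a) gives a point $e \in E(k)$. Define
  $j:U\to T$ by $j(t,z)=e^{-1}\cdot(t-\eta,z)$.

  Let $G=\Res_{A/k}\Gm$ and $\pi=(N_{A/L},N_{A/K}):G\to T$. Over an algebraic
  closure, $\pi$ sends a $2\times n$ matrix with invertible entries to its row
  products and column products. So its kernel $T'$ is a torus of dimension
  $n-1$, and $\pi$ is surjective because $\dim T=n+1$. Let
  $\theta \in H^1(U,T')$ be the pullback under $j$ of the torsor $\pi$. Its
  value at a point $u$ is $\partial(j(u))$, where $\partial$ is the connecting
  map of $1\to T'\to G\to T\to 1$.

  By (b), it suffices to approximate, at finitely many places, a point
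  $(u_v)\in U(\Ad_k)$ that is orthogonal to $\theta\cup\chi$ for all
  $\chi \in H^1(k,\widehat{T'})$. By (c), the family $(\theta(u_v))$ comes from
  a class in $H^1(k,T')$. Since $H^1(k,G)=0$, this class is $\partial(\tau)$
  for some $\tau\in T(k)$. Hence $j(u_v)\in\tau\cdot\pi(G(k_v))$ for all $v$.
  With $(\rho,\xi)=e\tau\in E(k)$, this says that every $u_v$ lifts to
  $Y_\rho(k_v)$ under the morphism
  \begin{equation*}
    Y_\rho\to U,\qquad (t,x)\mapsto(t,\xi N_{A/K}(x)).
  \end{equation*}
  Weak approximation on $Y_\rho$ finishes the proof.
\end{proof}

\section{Two counting lemmas}\label{sec:lemmas}

Let $F$ be an \'etale $\QQ$-algebra of dimension $r$ with maximal order
$\OO_F$. We write $\OO_{F,p}=\OO_F\otimes\ZZ_p$, $F_p=F\otimes\QQ_p$ and
$F_\infty=F\otimes\RR$. For $x \in F_\infty$, let $|x|$ be the largest
absolute value of its images under the homomorphisms $F_\infty\to\CC$ of
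$\RR$-algebras. Lebesgue measure on $F_\infty$ is normalized so that $\OO_F$
has covolume $1$. The density of a periodic set $\cA\subset\OO_F$ is denoted
by $\delta(\cA)$.

\begin{lemma}\label{lem:moments}
  For $Z\ge2$, let $\nu(u)$ be the number of $x\in\OO_F$ with $|x|\le Z$ and
  $|N_{F/\QQ}(x)|=u$. For each fixed integer $s\ge1$, we have
  \begin{equation*}
    \sum_{u\ge1}\nu(u)^s\ll Z^r(\log Z)^{O(1)}.
  \end{equation*}
\end{lemma}

\begin{proof}
  There are at most $\tau(u)^r$ ideals of norm $u$, where $\tau$ is the
  divisor function. If two of the elements counted by $\nu(u)$ generate the
  same ideal, their quotient is a unit $\varepsilon$ with
  $|\varepsilon|\le Z^r$. By Dirichlet's unit theorem, there are
  $O((\log Z)^r)$ such units. Thus $\nu(u)\ll\tau(u)^r(\log Z)^r$, and
  $\nu(u)=0$ for $u>Z^r$. Now apply the elementary bound
  $\sum_{u\le x}\tau(u)^a\ll_a x(\log x)^{2^a-1}$ with $a=rs$.
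\end{proof}

From now on, $R$ is an integer tending to infinity, and
\begin{equation*}
  B=\exp((\log R)^4).
\end{equation*}
Thus $B$ exceeds every fixed power of $R$, while $\log B=R^{o(1)}$. A quantity
is called \emph{negligible} if it is $O(R^{-J})$ for every fixed $J$. The next
lemma is a form of Brun's pure sieve. Its estimates depend only on $F$, on $D$
and on the constants implied in the hypotheses.

\begin{lemma}\label{lem:sieve}
  Fix $D\ge1$. Let $\cA_0\subset\OO_F$ be a union of residue classes modulo a
  positive integer $q\le R^{O(1)}$, and let $\cP$ be a set of primes
  $p\nmid q$ with $2D<p\le R^{O(1)}$. Let $\cA$ be obtained from $\cA_0$ by
  deleting, for each $p\in\cP$, a proportion at most $D/p$ of the classes
  modulo $p$.
  \begin{itemize}
  \item[(i)] We have $\delta(\cA)\ge\delta(\cA_0)R^{-o(1)}$.
  \item[(ii)] If $Z\ge B$, and $\psi:F_\infty\to\RR_{\ge0}$ has support in
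    $|x|\ll1$ and Lipschitz constant at most $R^{O(1)}$, then
    \begin{equation*}
      Z^{-r}\sum_{x\in\cA}\psi(x/Z)-\delta(\cA)\int\psi
      \quad\text{is negligible.}
    \end{equation*}
  \end{itemize}
\end{lemma}

\begin{proof}
  By Mertens' estimate, $\Lambda=\sum_{p\in\cP}D/p\ll\log\log R$. The Chinese
  remainder theorem gives $\delta(\cA)\ge\delta(\cA_0)\exp(-2\Lambda)$, which
  proves (i).

  Let $\omega(x)$ be the number of $p\in\cP$ for which $x$ lies in a deleted
  class, and let
  \begin{equation*}
    I_s(x)=1_{\cA_0}(x)\sum_{i=0}^s(-1)^i\binom{\omega(x)}{i}.
  \end{equation*}
  For $s=2\lceil(\log R)^2\rceil$, the Bonferroni inequalities give
  $I_{s+1}\le1_\cA\le I_s$. The mean value of $I_s-I_{s+1}$ is at most
  $\Lambda^{s+1}/(s+1)!\ll2^{-s}$. So the mean values of $I_s$ and $I_{s+1}$
  differ negligibly from $\delta(\cA)$.

  On a single class modulo an integer $e\le Z$, comparison of a Riemann sum
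  with its integral gives
  $Z^{-r}\sum\psi(x/Z)=e^{-r}\int\psi+O(R^{O(1)}/Z)$. Each of $I_s$ and
  $I_{s+1}$ is a signed sum of $R^{O(s)}$ indicator functions of classes with
  moduli $R^{O(s)}$. The total error is therefore $R^{O(s)}/Z$. This is
  negligible because $R^{O(s)}=\exp(O((\log R)^3))$, and (ii) follows.
\end{proof}

\section{Weak approximation on the torsors}\label{sec:Y}

This section contains the proof of Theorem~\ref{thm:Y}. Let $d=[k:\QQ]$ and
$D=nd$. We abbreviate $N_{A/L}$ to $N$. This map restricts to $N_{K/k}$ on $K$
and to the $n$-th power map on $L$.

Grouping the places of $k$ by the places of $\QQ$ below them, we are given
solutions $x_p\in A_p^\times$ of \eqref{eq:Y} for all $p\le\infty$, a finite
set $S$ of primes, and open neighborhoods $\cU_p\subset A_p^\times$ of $x_p$
for $p\in S\cup\{\infty\}$. We must find a solution $x\in A^\times$ lying in
every $\cU_p$. Implied constants may depend on these data and on the choices
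in Step~1, but not on $R$ or on the indices $i,j$ below.

\medskip

\noindent\textbf{Step 1: Local conditions.}
Fix $\beta\in\OO_L\setminus k$. Enlarge $S$ so that the following hold for all
primes $p\notin S$:
\begin{itemize}
\item $p>2D$, and $p$ is unramified in $A$;
\item $1,\beta$ is a basis of $\OO_{L,p}$ over $\OO_{k,p}$;
\item $\ell(ab)$ is a perfect $\OO_{k,p}$-valued pairing on $\OO_{L,p}$.
\end{itemize}
Since units are norms in unramified extensions of local fields, we have
\begin{equation}\label{eq:units}
  N(\OO_{A,p}^\times)=\OO_{L,p}^\times,\qquad
  N(\OO_{K,p}^\times)=\OO_{k,p}^\times\qquad(p\notin S).
\end{equation}
We may assume that $x_p\in\OO_{A,p}$ for $p\in S$. To arrange this, replace
$x$ by $ex$ and $\ell$ by $e^{-n}\ell$, for a suitable product $e$ of powers
of primes in $S$.

Choose a positive integer $M$ whose set of prime factors is $S$, such that for
$p\in S$ we have $y/w\in\cU_p$ whenever $y\in x_p+M\OO_{A,p}$ and
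$w\in1+M\OO_{K,p}$. The group $V_p=N(1+M\OO_{K,p})$ is open in
$\OO_{k,p}^\times$. Hence there is a power $M'$ of $M$ with
\begin{equation}\label{eq:Vp}
  1+M'\OO_{k,p}\subset V_p,\qquad
  \ell(N(x_p+M'\OO_{A,p}))\subset V_p\qquad(p\in S).
\end{equation}
Choose $y_0\in\OO_A$ congruent to $x_p$ modulo $M'\OO_{A,p}$ for all $p\in S$.

At infinity, choose compact neighborhoods $C_A\subset A_\infty^\times$ of
$x_\infty$ and $C_K\subset K_\infty^\times$ of $1$ with
$C_AC_K^{-1}\subset\cU_\infty$. Let $\lambda\ge0$ be a smooth function
supported in $C_K$, with $\lambda(1)>0$. The map
$N:K_\infty^\times\to k_\infty^\times$ is a submersion. Integration along its
fibers gives a smooth, compactly supported function $\kappa\ge0$ on $k_\infty$
with $\kappa(1)>0$ and
\begin{equation}\label{eq:kappa}
  \int_{K_\infty}\lambda(w)\psi(N(w))\,dw=\int_{k_\infty}\kappa(m)\psi(m)\,dm
\end{equation}
for all continuous $\psi$. Let $\mu\ge0$ be a smooth function supported in
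$C_A$, with $\mu(x_\infty)>0$ and $\kappa(\ell(N(y)))>\kappa(1)/2$ for all
$y\in\supp\mu$.

\medskip

\noindent\textbf{Step 2: The multipliers.}
Let $H=M'R^2$. For $1\le i\le R$ and $b \in L$, define
\begin{equation*}
  \alpha_i=1+M'(R^2+i+\beta),\qquad \ell_i(b)=\ell(\alpha_i^nb).
\end{equation*}
Then
\begin{equation}\label{eq:alpha}
  \alpha_i\equiv1\pmod{M'},\qquad |\alpha_i/H-1|\ll1/R.
\end{equation}
In particular $\alpha_i\in L^\times$, as $R$ is large.

For $i\ne j$, the elements $\alpha_i^n$ and $\alpha_j^n$ are linearly
independent over $k$. Indeed, suppose that $\gamma=\alpha_i/\alpha_j$ satisfies
$\gamma^n\in k$, and let $\sigma$ be the non-trivial $k$-automorphism of $L$.
Then $\gamma/\sigma(\gamma)$ is an $n$-th root of unity within $O(1/R)$ of
$1$, so it equals $1$. Hence $\gamma\in k$. Comparing the coefficients of
$\beta$ in $\alpha_i=\gamma\alpha_j$ gives $\gamma=1$ and $i=j$.

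By the hypothesis on $\ell$, the map $\Phi_{ij}=(\ell_i,\ell_j):L\to k^2$ is
therefore an isomorphism for $i \ne j$. In fixed $\ZZ$-bases of $\OO_L$ and
$\OO_k^2$, its matrix has rational entries of size at most $R^{O(1)}$ with a
fixed common denominator. By Cramer's rule, $\Phi_{ij}^{-1}$ has operator norm
at most $R^{O(1)}$, and there is a positive integer $q_{ij}\le R^{O(1)}$ with
\begin{equation}\label{eq:qij}
  q_{ij}\OO_k^2\subset\Phi_{ij}(\OO_L).
\end{equation}
Let $\cP$ be the set of primes outside $S$ that divide some $q_{ij}$.

\medskip

\noindent\textbf{Step 3: The counting problem.}
Consider the compact group $\Omega$ and its image under $N$, which by
\eqref{eq:units} are
\begin{equation*}
  \Omega=\prod_{p\in S}(1+M\OO_{K,p})\times\prod_{p\in\cP}\OO_{K,p}^\times,
  \qquad
  N(\Omega)=\prod_{p\in S}V_p\times\prod_{p\in\cP}\OO_{k,p}^\times.
\end{equation*}
Let $\cW=\OO_K\cap\Omega$ and $\cM=\OO_k\cap N(\Omega)$. Both sets are defined
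by congruences modulo $M'$ and by deleting the non-units modulo each
$p\in\cP$. The non-units form a proportion at most $D/p$, so
Lemma~\ref{lem:sieve}(i) gives $\delta(\cW),\delta(\cM)\ge R^{-o(1)}$.

Let $W=HB$. For $b\in\OO_L$ and $m\in k$, define
\begin{gather*}
  g(b)=\sum_{\substack{y\in y_0+M'\OO_A\\N(y)=b}}\mu(y/B),\qquad
  h(m)=\frac1{\delta(\cW)}\sum_{\substack{w\in\cW\\N(w)=m}}\lambda(w/W),\\
  h_0(m)=\frac{1_{\cM}(m)}{\delta(\cM)}\,\kappa(m/W^n),\qquad f=h-h_0.
\end{gather*}
It is enough to prove that, for large $R$,
\begin{equation}\label{eq:goal}
  \sum_{i=1}^R\sum_{b\in\OO_L}g(b)h(\ell_i(b))>0.
\end{equation}
Indeed, a non-zero term provides $i,y,w$ with $\ell(N(\alpha_iy))=N(w)$. Since
$N(w)\in k^\times$, the element
\begin{equation*}
  x=\frac{\alpha_iy}{w}=\frac{(\alpha_i/H)(y/B)}{w/W}
\end{equation*}
solves \eqref{eq:Y}. It lies in every $\cU_p$ by \eqref{eq:alpha} and Step~1.

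The function $f$ vanishes outside $\OO_k$, and $h_0$ is bounded by $R^{o(1)}$
and supported on $O(W^D)$ points. The absolute norms of $y$ and $w$ are
non-zero and are determined by $N(y)$ and $N(w)$. Hence
Lemma~\ref{lem:moments}, applied to $A$ and to $K$, gives
\begin{equation}\label{eq:moments}
  \sum_bg(b)^2\le B^{2D}R^{o(1)},\qquad \sum_m|f(m)|^s\le W^DR^{o(1)}
\end{equation}
for each fixed integer $s\ge1$.

\medskip

\noindent\textbf{Step 4: The contribution of $h_0$.}
We claim that, for each $i$,
\begin{equation}\label{eq:main}
  \sum_bg(b)h_0(\ell_i(b))\ge B^{2D}R^{-o(1)}.
\end{equation}
Let $y\in y_0+M'\OO_A$ with $\mu(y/B)\ne0$, and let
$m=\ell_i(N(y))=\ell(N(\alpha_iy))$. By \eqref{eq:alpha} and the choice of
$\mu$, we have $\kappa(m/W^n)\gg1$. By \eqref{eq:Vp} and \eqref{eq:alpha}, we
have $m\in V_p$ for $p\in S$, and $m$ is integral at all other primes. So
$m\in\cM$ provided that the form
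\begin{equation*}
  G_i(y)=N_{k/\QQ}(\ell_i(N(y)))
\end{equation*}
is non-zero modulo every $p\in\cP$. In a $\ZZ$-basis of $\OO_A$, this form has
degree $D$, and its coefficients are integral outside $S$.

Let $p\in\cP$. We check that $G_i$ does not vanish identically modulo $p$. For
each prime $\mathfrak p\mid p$ of $k$, the algebra $\OO_L/\mathfrak p\OO_L$ is
reduced, and the image of $\alpha_i$ in it is non-zero because its
$\beta$-coordinate is $M'$. So the image of $\alpha_i^n$ is non-zero, and
$\ell_i$ induces a non-zero linear form on this algebra. The algebra is
spanned by its units, since $p>2$. Hence there is $b\in\OO_{L,p}^\times$ with
$\ell_i(b)\in\OO_{k,p}^\times$. By \eqref{eq:units}, we have $b=N(y)$ for some
$y\in\OO_{A,p}$, and then $G_i(y)$ is a $p$-adic unit.

A non-zero polynomial of degree $D$ over $\mathbb F_p$ vanishes on a
proportion at most $D/p$ of all points. Lemma~\ref{lem:sieve}, with
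$\cA_0=y_0+M'\OO_A$, $\psi=\mu$ and $Z=B$, now gives \eqref{eq:main}.

\medskip

\noindent\textbf{Step 5: Cancellation of $f$ in residue classes.}
Let $q$ be one of the $q_{ij}$, let $a\in\OO_k$, and let
$\psi:k_\infty\to[0,1]$ have Lipschitz constant at most $R^{O(1)}$. We claim
that, uniformly in these data,
\begin{equation}\label{eq:cancel}
  W^{-D}\sum_{m\in a+q\OO_k}f(m)\psi(m/W^n)\quad\text{is negligible.}
\end{equation}
Let $\cW_a=\{w\in\cW:N(w)\in a+q\OO_k\}$ and $\cM_a=\cM\cap(a+q\OO_k)$. Apply
Lemma~\ref{lem:sieve}(ii) to these two sets, with modulus $qM'$, with the
primes of $\cP$ not dividing $q$, and with $Z=W$ and $Z=W^n$ respectively. Up
to a negligible error, the expression in \eqref{eq:cancel} becomes
\begin{equation*}
  \frac{\delta(\cW_a)}{\delta(\cW)}\int\lambda(w)\psi(N(w))\,dw
  -\frac{\delta(\cM_a)}{\delta(\cM)}\int\kappa(m)\psi(m)\,dm.
\end{equation*}
The two integrals agree by \eqref{eq:kappa}. The two fractions agree as well.
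Indeed, all prime factors of $q$ lie in $S\cup\cP$, and additive Haar measure
is invariant under multiplication by units. So the fractions are the
probabilities of $N(w)\equiv a$ and of $m\equiv a$ modulo $q$, for the Haar
probability measures of the groups $\Omega$ and $N(\Omega)$. The surjective
homomorphism $N$ carries the first measure to the second. This proves
\eqref{eq:cancel}.

\medskip

\noindent\textbf{Step 6: The contribution of $f$.}
Fix a smooth, compactly supported function $\varphi:L_\infty\to[0,1]$ that
equals $1$ on $N(\supp\mu)$. The Cauchy--Schwarz inequality and
\eqref{eq:moments} give
\begin{equation}\label{eq:CS}
  \Bigl|\sum_bg(b)\sum_{i=1}^Rf(\ell_i(b))\Bigr|^2
  \le B^{2D}R^{o(1)}\sum_{i,j=1}^R\Sigma_{ij},
\end{equation}
where
\begin{equation*}
  \Sigma_{ij}=\sum_{b\in\OO_L}\varphi(b/B^n)f(\ell_i(b))f(\ell_j(b)).
\end{equation*}

For $i\ne j$, we use $(m,m')=\Phi_{ij}(b)$ as coordinates:
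\begin{equation*}
  \Sigma_{ij}=\sum_{m'\in\OO_k}f(m')
  \sum_{\substack{m\in\OO_k\\(m,m')\in\Phi_{ij}(\OO_L)}}
  f(m)\,\varphi\bigl(B^{-n}\Phi_{ij}^{-1}(m,m')\bigr).
\end{equation*}
By \eqref{eq:qij}, the inner sum runs over a union of at most $q_{ij}^d$
classes modulo $q_{ij}$. Its weight, as a function of $m/W^n$, has Lipschitz
constant $O(H^n\|\Phi_{ij}^{-1}\|)\le R^{O(1)}$. So \eqref{eq:cancel} applies
to each class. Using \eqref{eq:moments} with $s=1$ for the outer sum, and
$W/B\ll R^2$, we find that $B^{-2D}\Sigma_{ij}$ is negligible.

For $i=j$, note that there are $O(B^{2D})$ points $b\in\OO_L$ with
$\varphi(b/B^n)\ne0$. A fiber of $\ell_i$ contains $O(B^D)$ of them, because it
is an affine subspace of dimension $d$ over $\QQ$, whose points are determined
by $d$ of their $2d$ coordinates. H\"older's inequality with exponent $s=4D$
and \eqref{eq:moments} give
\begin{equation*}
  \Sigma_{ii}\ll(B^{2D})^{1-1/s}\Bigl(B^D\sum_m|f(m)|^{2s}\Bigr)^{1/s}
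  \le B^{2D}H^{1/4}R^{o(1)}=B^{2D}R^{1/2+o(1)}.
\end{equation*}

Altogether, $\sum_{i,j}\Sigma_{ij}\le B^{2D}R^{3/2+o(1)}$. Since $h=h_0+f$, it
follows from \eqref{eq:main} and \eqref{eq:CS} that the sum in \eqref{eq:goal}
is at least
\begin{equation*}
  B^{2D}\bigl(R^{1-o(1)}-R^{3/4+o(1)}\bigr).
\end{equation*}
This is positive for large $R$, and Theorem~\ref{thm:Y} is proved.
\hfill$\square$

\section{Quadratic polynomials represented by a norm over $k$}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Suppose first that $P(t)=c(t-t_0)^2$. Then $U$ is a principal homogeneous
  space of the group $\{s^2=N_{K/k}(z)\} \subset \Gm\times\Res_{K/k}\Gm$. This
  group is a torus, because the character $(2,-1,\dots,-1)$ is primitive. So
  fact (a) of Section~\ref{sec:torsors} applies.

  Otherwise $P(t)$ is separable, and we use the notation of
  Proposition~\ref{prop:descent}. Define $\ell_0:L\to k$ by
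  $\ell_0(a_0-a_1\eta)=a_1$ for $a_0,a_1\in k$. The pairing $\ell_0(ab)$ has
  determinant $-1$ in the basis $1,\eta$. For every $\rho\in L^\times$, the
  form $\ell(b)=\ell_0(\rho b)$ therefore satisfies the hypothesis of
  Theorem~\ref{thm:Y}. The projection $(t,x)\mapsto x$ identifies $Y_\rho$ with
  the variety \eqref{eq:Y}. Hence every $Y_\rho$ satisfies weak approximation,
  and Proposition~\ref{prop:descent} completes the proof.
\end{proof}

\begin{remark}
  For $[K:k]=4$ and irreducible $P(t)$, the group $\Br(X^c)$ is computed over
  every number field in \cite[Theorems~3 and~4]{DSW15}. Whenever it consists
  of constant classes, Theorem~\ref{thm:main} gives the Hasse principle and
  weak approximation for $X$. Thus the corollary drawn from that computation
  in \cite{DSW15} for $k=\QQ$ holds for all $k$.
\end{remark}

\end{document}
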